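\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{conjmain}[main]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\GW}{\mathrm{GW}}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Mov}{Mov}
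\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Mirror symmetry and the cone conjecture for Batyrev threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Morrison's cone conjecture, for both the ample and the movable cone, for every Calabi--Yau threefold whose genus-zero Gromov--Witten invariants are computed by the periods of an algebraic mirror family. We also prove that such a threefold has finitely many minimal models up to isomorphism. The theorem applies to all simply connected threefolds in Batyrev's construction whose divisor classes come from the ambient toric variety, and to all of their deformations.
\end{abstract}
\maketitle

\section{Introduction}

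Mirror symmetry identifies the complexified K\"ahler cone of a Calabi--Yau threefold $X$, near infinity, with part of the complex moduli space of its mirror. That moduli space is an algebraic variety. On the other hand, the K\"ahler cone may have infinitely many faces, and $X$ may admit infinitely many flops. Morrison proposed that this infinitude should be entirely due to symmetries of $X$, and so arrived at his cone conjecture \cite{Mor93,Mor96}. Since the work of Kawamata \cite{Kaw97}, it has been one of the main open problems in the birational geometry of Calabi--Yau varieties.

The cone conjecture holds for K3 surfaces \cite{Ste}, for Calabi--Yau pairs of dimension two \cite{Tot}, and for hyperk\"ahler manifolds \cite{AV}. For simply connected threefolds it has been verified in families whose birational geometry can be described explicitly, such as Schoen's fibre products \cite{GM} and hypersurfaces in a product of projective lines \cite{CO}, and in some cases of Picard number two \cite{LP}; see \cite{LOP} for a survey. In general, Szendr\H{o}i proved that there are finitely many polarizations of bounded degree up to automorphism \cite{Sze}, and Lutz proved that the conjecture is invariant under deformation \cite{Lut}.

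Meanwhile, mirror symmetry has become a theorem for the mirror pairs constructed by Batyrev \cite{Bat}. Givental and Iritani established it for variations of Hodge structure \cite{Giv,Iri}. Ganatra, Hanlon, Hicks, Pomerleano and Sheridan established its homological form for a large class of pairs \cite{GHHPS}. To our knowledge, however, the passage from mirror symmetry to the cone conjecture has remained a heuristic. In this paper we prove that implication, and deduce the conjecture for Batyrev threefolds.

The introduction proceeds as follows. Section \ref{ss:toric} introduces the toric data. Sections \ref{ss:bir} and \ref{ss:hodge} describe the cones and the variation of Hodge structure attached to a Calabi--Yau threefold. The conjecture is stated in Section \ref{ss:conj}, our results in Section \ref{ss:statement}, and the proof is outlined in Section \ref{ss:overview}.

\subsection{Toric data}\label{ss:toric}

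In this paper a \emph{Calabi--Yau threefold} is a smooth, simply connected, complex projective threefold with trivial canonical bundle. Following \cite{Bat} and the notation of \cite{GHHPS}, let:
\begin{itemize}
\item $M\cong\Z^4$ be a lattice, $\Delta\subset M_\R$ a reflexive polytope, and $\Delta^*\subset M^*_\R$ its polar dual;
\item $P$ be the set of lattice points on faces of $\Delta^*$ of codimension at least $2$;
\item $Y$ be the toric variety of a projective simplicial refinement of the normal fan of $\Delta$, with rays generated by $P$;
\item $X_\Delta\subset Y$ be a general anticanonical hypersurface.
\end{itemize}
The threefold $X_\Delta$ is smooth, with trivial canonical bundle. It is simply connected if and only if $P$ generates $M^*$. This holds for all but $16$ of the $473{,}800{,}776$ four-dimensional reflexive polytopes \cite{KS,BK}.

\begin{defn}
The \emph{connectedness condition} holds if there is no edge of $\Delta$ such that both the edge and the dual face of $\Delta^*$ have interior lattice points.
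\end{defn}

This condition appears as a hypothesis in \cite{GHHPS}; in the physics literature such polytopes are called favourable. By Batyrev's formula for $h^{1,1}$, it holds if and only if $H^2(Y;\Q)\to H^2(X_\Delta;\Q)$ is surjective.

\subsection{Birational construction}\label{ss:bir}

Let $X$ be a Calabi--Yau threefold. Its Picard group is the lattice $H^2(X;\Z)$, whose rank we denote by $h$. We write $\Amp(X)\subset H^2(X;\R)$ for the ample cone, $\Nef(X)$ for its closure, and $\Mov(X)$ for the interior of the cone generated by movable divisors. For an open convex cone $\cC$, let $\cC^+$ be the convex hull of the rational points in its closure.

A \emph{minimal model} of $X$ is a Calabi--Yau threefold $X'$ with a birational map to $X$. The map is an isomorphism in codimension one and is a composition of flops \cite{Kaw88,Kol}. We use it to identify $H^2(X';\Z)$ with $H^2(X;\Z)$. The cubic form $\mu_{X'}$ on this lattice depends on $X'$. The ample cones of the minimal models form a dense subset of $\Mov(X)$ \cite{Kaw88,Kaw97}.

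\subsection{Hodge-theoretic construction}\label{ss:hodge}

Write $H^2=H^2(X;\Q)$, let $H_2$ be its dual, and set
\[
V:=H^{\mathrm{ev}}(X;\Q)=\Q\oplus H^2\oplus H_2\oplus\Q\cdot\pt,\qquad Q(a,b):=a_0b_3-a_1b_2+a_2b_1-a_3b_0 .
\]
Let $\cD$ be the period domain of weight three Hodge structures on $V$, polarized by $Q$, with Hodge numbers $(1,h,h,1)$. A holomorphic function $G$ on an open subset of $H^2_\C$ determines a vector
\begin{equation}\label{eq:Omega}
\Omega_G(t):=\big(1,\ t,\ \partial G,\ t\cdot\partial G-2G\big)\in V_\C .
\end{equation}
It also determines a flag $\Phi_G(t)$: the line $F^3$ is spanned by $\Omega_G$, the space $F^2$ by $\Omega_G$ and its first derivatives, and $F^1=(F^3)^\perp$. The map $\Phi_G$ is an immersion and satisfies Griffiths transversality.

Let $\GW_\beta(X)$ be the genus-zero Gromov--Witten invariant of a nonzero curve class $\beta\in H_2$. Given a constant $c\in\C$, we set
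\begin{equation}\label{eq:potential}
G_X(t):=\frac{t^3}{6}+f_X(t),\qquad f_X(t):=c+\frac1{(2\pi i)^3}\sum_\beta \GW_\beta(X)\,e^{2\pi i\,\beta\cdot t}.
\end{equation}
Where the series converges, $\Phi_X:=\Phi_{G_X}$ is the A-model variation of Hodge structure, written in a flat frame \cite[Chapter 8]{CoxKatz}.

\begin{defn}\label{def:mirror}
We say that $X$ \emph{has an algebraic mirror} if there exist a constant $c$, an ample class $\omega$, a neat arithmetic subgroup $\Gamma\subset\Sp(V)$, and a period map $\cM\to\Gamma\backslash\cD$ from a smooth connected quasi-projective variety, with the following property. For all large $r$ and all $t$ near $ir\omega$, the series $f_X(t)$ converges absolutely, and $\Phi_X(t)$ is a point of $\cD$ lying over the closure $\cP$ of the image of $\cM$.
\end{defn}

In other words, the A-model variation of Hodge structure should agree, near the large volume limit, with a variation of Hodge structure over an algebraic base. This is a weak form of the classical mirror conjecture.

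\subsection{The cone conjecture}\label{ss:conj}

\begin{conjmain}[Morrison]\label{conj:cone}
Let $X$ be a Calabi--Yau threefold.
\begin{enumerate}
\item The action of $\Aut(X)$ on $\Amp(X)^+$ has a rational polyhedral fundamental domain.
\item The action of $\Bir(X)$ on $\Mov(X)^+$ has a rational polyhedral fundamental domain.
\end{enumerate}
\end{conjmain}

\subsection{Statement}\label{ss:statement}

\begin{main}\label{main:general}
Let $X$ be a Calabi--Yau threefold which has an algebraic mirror. Then Conjecture \ref{conj:cone} holds for $X$, and $X$ has finitely many minimal models up to isomorphism.
\end{main}

\begin{main}\label{main:batyrev}
Suppose that $P$ generates $M^*$ and that the connectedness condition holds. Then every Calabi--Yau threefold deformation equivalent to $X_\Delta$ satisfies Conjecture \ref{conj:cone}, and has finitely many minimal models up to isomorphism.
\end{main}

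We comment on the hypotheses, and on what is not proved.

\begin{rmk}
Neither theorem assumes that the complex structure is general. Theorem \ref{main:batyrev} imposes no smoothness condition on the toric variety of the mirror, and no bound on the Picard number. In particular it applies to the simply connected threefolds whose Fukaya categories are studied in \cite{GHHPS}.
\end{rmk}

\begin{rmk}
We prove no new equivalence of categories. Homological mirror symmetry enters only as motivation, since it implies Hodge-theoretic mirror symmetry \cite{GPS,GS} and it is the latter that we use. We take it from \cite{Iri}, which also identifies the rational structures.
\end{rmk}

\begin{rmk}
The connectedness condition is needed only because the mirror theorem of \cite{Iri} concerns ambient cohomology classes. We have not been able to remove it. By Theorem \ref{main:general}, it would suffice to extend that mirror theorem to all of $H^2(X_\Delta)$.
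\end{rmk}

\begin{rmk}
Kawamata's version of the conjecture \cite{Kaw97} replaces $\Amp(X)^+$ and $\Mov(X)^+$ by cones of effective classes. To pass to it, one needs to know that every rational nef class on a minimal model is effective. We do not address that problem.
\end{rmk}

\subsection{Overview of proof}\label{ss:overview}

Call a class in $H^2_\R$ \emph{totally irrational} if it lies on no rational hyperplane. Most of the paper is devoted to the following statement, in which no automorphisms appear.

\begin{prop}\label{prop:key}
Suppose that $X$ has an algebraic mirror. Then there is a constant $d$ with the following property. For every minimal model $X'$, every totally irrational class in $\Amp(X')$ lies in a cone generated by finitely many integral nef classes on $X'$ whose sum $H$ is ample and has $\mu_{X'}(H,H,H)\le d$.
\end{prop}

The cones come from the boundary of the mirror moduli space. In Section \ref{sec:setup} we show that $\Phi_X$ takes values in $\cP$ at infinity in every ample direction, even though the mirror theorem may only concern a small subcone. In Section \ref{sec:flops} we continue $\Phi_X$ across flops and obtain the same statement for every minimal model.

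By a theorem of Bakker--Brunebarbe--Tsimerman, $\cP$ is algebraic. We fix a normal crossings compactification of a resolution of $\cP$. In Section \ref{sec:corners} we show that a totally irrational ample direction always tends to a zero-dimensional boundary stratum. There are only finitely many of these strata, and the monodromy cone of each one becomes a simplicial cone $\Pi\subset H^2_\R$ of bounded type.

It is not clear from the construction that $\Pi$ consists of nef classes. What we know is that its interior satisfies the hard Lefschetz theorem, and is positive on every class with a nonzero Gromov--Witten invariant. In Section \ref{sec:walls} we use Wilson's analysis of the walls of the nef cone to show that the only walls which can cut $\Pi$ are reflection hyperplanes. Reduction theory bounds those, which proves Proposition \ref{prop:key}.

Finally, by Szendr\H{o}i's argument there are only finitely many polarized minimal models of bounded degree. This produces the automorphisms, and the main results follow in Section \ref{sec:main}.

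\begin{rmk}
Besides Morrison's heuristic, we borrow two ideas. The use of Gromov--Witten invariants and the cubic form to locate the walls of the nef cone is due to Wilson \cite{Wil99}. The reflections attached to elliptic ruled surfaces go back to \cite{Wil92}, and are used to study the cone conjecture in \cite{Lut}.
\end{rmk}

\section{Hodge-theoretic setup}\label{sec:setup}

Throughout Sections \ref{sec:setup}--\ref{sec:walls} we fix a threefold $X$ with an algebraic mirror, together with the data $c$, $\Gamma$, $\cP$ of Definition \ref{def:mirror}. The space $(V,Q)$ is the same for all minimal models $X'$, and we define $G_{X'}$, $f_{X'}$ and $\Phi_{X'}$ using the same constant $c$. Products in $V$ are cup products on the minimal model under discussion. We write $\B$ for a small disc centred at $0\in\C$, and $\B^*=\B\setminus\{0\}$.

\subsection{Potentials}

If $G=t^3/6+f$, then \eqref{eq:Omega} can be rewritten as
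\begin{equation}\label{eq:factor}
\Omega_G(t)=e^t\cdot(1+\partial f-2f\,\pt).
\end{equation}
Hence $\Phi_G(t)=e^t\phi(t)$, where the flag $\phi(t)$ has $F^3$ spanned by $1+\partial f-2f\,\pt$, and $F^2$ spanned by this vector and the vectors
\begin{equation}\label{eq:phi}
u+\partial_u\partial f-(\partial_uf)\,\pt,\qquad u\in H^2 .
\end{equation}
When $f=0$ we denote this flag by $\phi_0$. Note that $\Phi_{X'}(t+n)=e^n\Phi_{X'}(t)$ for $n\in H^2(X;\Z)$.

Let $W$ be the filtration of $V$ by the subspaces $H^{\ge2k}$. Let $U\subset\Sp(V)$ be the group of rational elements which preserve $W$ and act trivially on its graded pieces. If $R(t)=\frac12At\cdot t+b\cdot t+b_0$ is a quadratic polynomial with rational coefficients, then \eqref{eq:Omega} shows that
\begin{equation}\label{eq:gR}
\Phi_{G+R}=g_R\Phi_G,\qquad g_R(a):=(a_0,\ a_1,\ a_2+Aa_1+a_0b,\ a_3-b\cdot a_1-2b_0a_0),
\end{equation}
and $g_R\in U$.

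\subsection{Positivity}

We say that $\omega\in H^2_\R$ is a \emph{Hodge--Riemann class} for a cubic form if $\omega^3>0$ and the form $(x,y)\mapsto\omega xy$ has signature $(1,h-1)$. Ample classes have this property.

\begin{lem}\label{lem:positive}
Let $K$ be a compact set of Hodge--Riemann classes.
\begin{enumerate}
\item For $\Im t\in K$ we have $e^t\phi_0\in\cD$.
\item For every $B>0$ there exists $r_0$ with the following property. Suppose that $\Im t\in rK$ with $r\ge r_0$, and that $f$ and its first two derivatives at $t$ are bounded by $B$. Then $\Phi_{t^3/6+f}(t)\in\cD$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $e^{\Re t}$ is real and symplectic, so it preserves $\cD$ and may be ignored.

(1) Let $t=i\omega$. The vector $\Omega=e^{i\omega}$ has $i^3Q(\Omega,\bar\Omega)=\frac43\omega^3>0$. The orthogonal complement of $\bar\Omega$ in $F^2$ is spanned by $e^{i\omega}(\omega+\frac{3i}2)$ and by the vectors $e^{i\omega}\alpha$ with $\omega^2\alpha=0$. These two summands are orthogonal for the Hermitian form $iQ(v,\bar v)$. It takes the values $\omega^3$ and $-2\omega\alpha\bar\alpha$ on them, so it is positive definite.

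(2) Let $\rho_r$ act on $H^{2k}$ by $r^{-k}$. It multiplies $Q$ by $r^{-3}$, so it preserves $\cD$. We have $\rho_r\,e^{ir\omega}\phi(t)=e^{i\omega}\rho_r\phi(t)$. By \eqref{eq:factor} and \eqref{eq:phi}, $\rho_r\phi(t)\to\phi_0$ as $r\to\infty$, at a rate depending only on $B$. The claim follows from (1), since $\cD$ is open and $K$ is compact.
\end{proof}

\subsection{The period image}

We use the following results. `Definable' refers to the o-minimal structure $\R_{\mathrm{an},\exp}$.

\begin{thm}[{\cite[Theorems 1.3, 1.5 and 4.1]{BKT}, \cite[Theorem 1.1]{BBT}}]\label{thm:tame}
\leavevmode
\begin{enumerate}
\item Period maps on smooth quasi-projective varieties are definable. The closure $\cP\subset\Gamma\backslash\cD$ of a period image is an irreducible closed analytic subset. It has the structure of a quasi-projective variety, for which the inclusion is definable.
\item A period map on $(\B^*)^h$ with unipotent monodromy is definable after shrinking $\B$. Its lift to the universal cover, restricted to a product of vertical strips over the smaller polydisc, takes values in a finite union of Siegel sets.
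\end{enumerate}
\end{thm}

Let $\tilde\cP\subset\cD$ be the preimage of $\cP$. It is a closed analytic subset.

\begin{lem}
We have $\dim\cP=h$.
\end{lem}

\begin{proof}
The lines $F^3$ at points of $\tilde\cP$ include the $h$-dimensional family spanned by the vectors $\Omega_{G_X}(t)$. So the locally defined map $F^3\colon\cP\to\mathbb P(V_\C)$ has generic rank at least $h$. By transversality, its differential takes values in $\Hom(F^3,F^2/F^3)$, which has dimension $h$. Thus, at a general point, the rank is $h$ and $F^2$ is the tangent space to the cone swept out by $F^3$. It follows that $F^3$ locally determines the whole flag.
\end{proof}

Choose a projective compactification $\bar\cP$ of $\cP$, and a resolution $\bar\cN\to\bar\cP$ such that the preimage $\cN$ of $\cP$ is the complement of a simple normal crossings divisor. Then $\cN\to\Gamma\backslash\cD$ is a period map. Its local monodromies are unipotent, because $\Gamma$ is neat. We call the zero-dimensional strata of $\bar\cN\setminus\cN$ \emph{corners}. There are finitely many of them.

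\subsection{Spreading over the ample cone}

\begin{defn}
A minimal model $X'$ is \emph{reached} if there exists $g\in U$ with the following property. For each compact set $K\subset\Amp(X')$ there is an $r_0$ such that $f_{X'}(t)$ converges absolutely and $g\Phi_{X'}(t)\in\tilde\cP$ whenever $\Im t\in rK$ with $r\ge r_0$.
\end{defn}

\begin{lem}\label{lem:spread}
Let $g\in U$, $x\in H^2_\R$ and $\omega\in\Amp(X')$. Suppose that for all large $r$ and all $t$ near $x+ir\omega$, the series $f_{X'}(t)$ converges absolutely and $g\Phi_{X'}(t)\in\tilde\cP$. Then $X'$ is reached, using the same $g$. In particular, $X$ is reached, using $g=1$.
\end{lem}

\begin{proof}
Choose a compact convex set $K'\subset\Amp(X')$ whose interior contains $K$ and $\omega$. There is an $\epsilon>0$ such that $\omega'\cdot\beta\ge\epsilon\,\omega\cdot\beta$ for all $\omega'\in K'$ and all effective $\beta$. So for large $r_0$, the series $f_{X'}$ converges absolutely on the tube
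\[
T:=\Big\{t:\ \Im t\in\bigcup_{r>r_0}r\cdot\operatorname{int}K'\Big\},
\]
and it is bounded there together with its first two derivatives. By Lemma \ref{lem:positive}, after increasing $r_0$ we have $g\Phi_{X'}(T)\subset\cD$. The preimage of $\tilde\cP$ in $T$ is a closed analytic subset with non-empty interior. Since $T$ is convex, it is all of $T$.
\end{proof}

\section{Continuation across flops}\label{sec:flops}

The aim of this section is to prove:

\begin{prop}\label{prop:reached}
Every minimal model of $X$ is reached.
\end{prop}

Let $X_1\dashrightarrow X_2$ be the flop of an extremal ray between two minimal models. Let $\gamma\in H_2$ be the primitive integral class on the ray which is contracted on $X_1$. We use the flop formula for Gromov--Witten invariants.

\begin{thm}[{\cite[Theorem A]{LR}; see also \cite{Mor96} and \cite[Section 1]{Wil99}}]\label{thm:flop}
There are integers $k_j\ge0$ for $j\ge1$, finitely many of them nonzero, such that:
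\begin{enumerate}
\item $\GW_\beta(X_1)=\GW_\beta(X_2)$ for $\beta\notin\Z\gamma$;
\item $\GW_{m\gamma}(X_1)=\GW_{-m\gamma}(X_2)=\sum_{j\mid m}k_j(j/m)^3$ for $m>0$;
\item $\mu_{X_2}(t,t,t)=\mu_{X_1}(t,t,t)-\sum_jk_j(j\gamma\cdot t)^3$.
\end{enumerate}
\end{thm}

Here $k_j$ is the number of $(-1,-1)$-curves of class $j\gamma$ into which the exceptional locus breaks under a general local deformation.

\begin{proof}[Proof of Proposition \ref{prop:reached}]
By Lemma \ref{lem:spread} and induction on the number of flops, it suffices to show that if $X_1$ is reached, using $g\in U$, then $X_2$ is reached.

The two nef cones share a facet in $\gamma^\perp$. Choose a segment $K$ from $\omega_1\in\Amp(X_1)$ to $\omega_2\in\Amp(X_2)$ which crosses this facet at a rational point $\omega_0$ in its relative interior. Write $K_l=[\omega_l,\omega_0]$ for $l=1,2$. The class $\omega_0$ is the pullback of an ample class under a small contraction, so it is a Hodge--Riemann class on both models \cite[Theorem 2.3.1]{dCM}. Therefore $K_l$ consists of Hodge--Riemann classes for $\mu_{X_l}$.

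Put $y_j=j\gamma\cdot t$. By Theorem \ref{thm:flop},
\[
f_{X_1}=f+\sum_j\frac{k_j}{(2\pi i)^3}\Li_3(e^{2\pi iy_j}),\qquad
f_{X_2}=f+\sum_j\frac{k_j}{(2\pi i)^3}\Li_3(e^{-2\pi iy_j}),
\]
where $f$ consists of the constant $c$ and the terms with $\beta\notin\Z\gamma$.

Every class $\beta$ contributing to $f$ is effective on both models, so it is non-negative on $\Nef(X_1)+\Nef(X_2)$. The segment $K$ lies in the interior of this cone. Hence there is an $\epsilon>0$ such that $\omega\cdot\beta\ge\epsilon\,\omega_1\cdot\beta$ for all such $\beta$ and all $\omega$ near $K$. Since $f_{X_1}$ converges absolutely at $ir\omega_1$ for large $r$, it follows that $f$ converges absolutely near the set $\{\Im t\in rK\}$ for large $r$. Moreover $f$ and its first two derivatives are bounded there, uniformly in $r$. In particular $f_{X_2}$ converges absolutely when $\Im t$ is near $r\omega_2$.

Choose $x\in H^2_\R$ with $0<j\gamma\cdot x<1$ whenever $k_j\ne0$. On the strip $0<\Re y<1$, both $\Li_3(e^{2\pi iy})$ and $\Li_3(e^{-2\pi iy})$ are holomorphic, and
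\[
\frac{\Li_3(e^{2\pi iy})}{(2\pi i)^3}=\frac{\Li_3(e^{-2\pi iy})}{(2\pi i)^3}-\frac16\Big(y^3-\frac32y^2+\frac12y\Big).
\]
So $G_{X_1}$ and $G_{X_2}$ extend holomorphically to a neighbourhood of the path $x+irK$. By Theorem \ref{thm:flop}(3) the cubic terms cancel, and the extensions satisfy $G_{X_1}=G_{X_2}+R$ for a quadratic polynomial $R$ with rational coefficients. By \eqref{eq:gR}, along the path we have
\[
g\Phi_{X_1}=gg_R\Phi_{X_2}.
\]

On $x+irK_l$, the function $f_{X_l}$ and its first two derivatives are bounded uniformly in $r$. Indeed, the arguments of the polylogarithms stay in the closed unit disc and at a fixed distance from $1$. By Lemma \ref{lem:positive}, applied to each half in turn, for large $r$ the map $g\Phi_{X_1}$ sends a connected neighbourhood of the whole path into $\cD$. It takes values in $\tilde\cP$ near $x+ir\omega_1$, and hence on all of this neighbourhood. Thus $gg_R\Phi_{X_2}(t)\in\tilde\cP$ for $t$ near $x+ir\omega_2$. Lemma \ref{lem:spread} completes the proof.
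\end{proof}

\section{Corners of the mirror moduli space}\label{sec:corners}

We write $\Pi^\circ$ for the interior of a cone $\Pi$. The main result of this section is the following.

\begin{prop}\label{prop:corner}
There is a finite set $\cT$ of isomorphism classes of triples, each consisting of a lattice, a cubic form and a rational simplicial cone, with the following property. Let $X'$ be a minimal model and let $\omega\in\Amp(X')$ be totally irrational. Then there is a rational simplicial cone $\Pi$ with $\omega\in\Pi^\circ$ such that:
\begin{enumerate}
\item every class in $\Pi^\circ$ is a Hodge--Riemann class for $\mu_{X'}$;
\item the triple $(H^2(X';\Z),\mu_{X'},\Pi)$ belongs to $\cT$;
\item if $\GW_\beta(X')\ne0$, then $D\cdot\beta>0$ for all $D\in\Pi^\circ$.
\end{enumerate}
\end{prop}

For the rest of the section we fix $X'$ and $\omega$, and an element $g\in U$ provided by Proposition \ref{prop:reached}.

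\subsection{Extension to the boundary}

A \emph{frame} is a basis $e_1,\dots,e_h$ of $H^2_\R$ consisting of integral ample classes, such that $\omega$ lies in the interior of the cone they span, and $ge^{e_l}g^{-1}\in\Gamma$ for each $l$. Frames exist, because $ge^ng^{-1}$ is rational and unipotent, and so lies in $\Gamma$ when $n$ is sufficiently divisible.

Given a frame, write $t=\sum t_le_l$ and $q_l=e^{2\pi it_l}$. Then $f_{X'}$ is a convergent power series in $q$. Since $X'$ is reached, $g\Phi_{X'}$ descends to a period map
\[
\varphi\colon(\B^*)^h\to\cP .
\]

\begin{lem}\label{lem:extend}
The frame can be chosen so that, after shrinking $\B$, the map $\varphi$ lifts to a holomorphic map $\bar\varphi\colon\B^h\to\bar\cN$ with $\bar\varphi((\B^*)^h)\subset\cN$.
\end{lem}

\begin{proof}
Start with any frame. By Theorem \ref{thm:tame}, the graph of $\varphi$ is a definable subset of $\B^h\times\bar\cP$, so it has finite $2h$-dimensional volume. By Bishop's theorem \cite{Bis}, its closure is analytic. Thus $\varphi$ extends to a meromorphic map $\B^h\dashrightarrow\bar\cP$. Since $\varphi$ is an immersion and $\dim\cP=h$, its image lies in no proper subvariety. So it lifts to a meromorphic map to $\bar\cN$. After embedding $\bar\cN$ in projective space, we can write this lift as $[p_0:\dots:p_s]$ for convergent power series $p_j(q)$.

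Regard the exponent of a monomial $e^{2\pi i\,m(t)}$ as a linear functional $m$ on $H^2$ which takes non-negative integer values on the $e_l$. Only finitely many such functionals have $m(\omega)$ below a given bound. They take distinct values on $\omega$, because $\omega$ is totally irrational. Hence, among all exponents occurring in the $p_j$, there is a unique $m_0$ minimizing $m(\omega)$. Moreover, for all $\omega'$ in some conical neighbourhood of $\omega$, we have $m(\omega')>m_0(\omega')$ for every other exponent $m$ which occurs.

Choose a new frame inside this neighbourhood, consisting of positive integer combinations of the $e_l$. In the new coordinates, each $p_j$ is a convergent power series divisible by $e^{2\pi i\,m_0(t)}$, and at least one of the quotients is nonzero at the origin. So the lift is holomorphic. Its projection to $\bar\cP$ agrees with $\varphi$ on $(\B^*)^h$, which gives the last assertion.
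\end{proof}

\subsection{The monodromy cone}

Let $p=\bar\varphi(0)$. Choose coordinates $z_1,\dots,z_h$ centred at $p$ in which the boundary is $\{z_1\cdots z_k=0\}$. For $a\le k$, the function $z_a\circ\bar\varphi$ vanishes at the origin and has no zeros on $(\B^*)^h$. Therefore
\[
z_a\circ\bar\varphi=e^{2\pi i\,x_a},\qquad x_a=m_a(t)+u_a(q),
\]
where $u_a$ is holomorphic on $\B^h$, and $m_a$ is a nonzero functional taking non-negative integer values on the $e_l$. In particular $m_a(\omega)>0$.

By the nilpotent orbit theorem \cite[Theorem 4.12]{Sch}, a lift of the period map of $\cN$ near $p$ has the form $\exp(\sum_{a\le k}x_aN_a)\Psi(z)$. Here the $N_a$ are commuting logarithms of local monodromies, and $\Psi$ is a holomorphic map from a neighbourhood of $p$ to the flag variety. We choose the lift so that
\begin{equation}\label{eq:compare}
g\Phi_{X'}(t)=\exp\Big(\sum_{a\le k}x_aN_a\Big)\Psi(z).
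\end{equation}
Up to ordering and simultaneous conjugation by $\Gamma$, the $N_a$ depend only on $p$.

Translate $t$ by $e_l$ in \eqref{eq:compare}. Since $\Gamma$ acts freely on $\cD$, we obtain $ge^{e_l}g^{-1}=\exp(\sum_am_a(e_l)N_a)$. Taking logarithms,
\[
g\circ(n\cup-)\circ g^{-1}=\sum_{a\le k}m_a(n)N_a\qquad\text{for all }n\in H^2 .
\]
The left side is injective in $n$. It follows that $k=h$, so that \emph{$p$ is a corner}, and that $m_1,\dots,m_h$ is a basis of $H_2$. Let $n_1,\dots,n_h\in H^2$ be the dual basis. Then
\begin{equation}\label{eq:Na}
N_a=g\circ(n_a\cup-)\circ g^{-1}.
\end{equation}
We define $\Pi$ to be the cone spanned by the $n_a$. Since $\omega=\sum m_a(\omega)n_a$, we have $\omega\in\Pi^\circ$.

\begin{proof}[Proof of Proposition \ref{prop:corner}(1)]
All elements in the interior of a local monodromy cone have the same weight filtration \cite[Theorem 3.3]{CK}. For the ample class $\omega$ this filtration is $W$, by the hard Lefschetz theorem. So for every $D\in\Pi^\circ$ we have $D^3\ne0$, and the form $(x,y)\mapsto Dxy$ is nondegenerate. As $\Pi^\circ$ is connected, the sign of $D^3$ and the signature are the same as for $\omega$.
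\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corner}(2)]
Fix a lattice $V_\Z\subset V$ preserved by $\Gamma$. Let $V'_\Z=\Z\oplus H^2(X;\Z)\oplus H^2(X;\Z)^*\oplus\Z$, and fix an integer $\ell>0$ with $\ell V_\Z\subset V'_\Z$ and $\ell V'_\Z\subset V_\Z$. These choices do not depend on $X'$ or $\omega$. Since $g\in U$, equation \eqref{eq:Na} shows that the $H^2$-component of $\exp(N_a)(1)$ is $n_a$. As $\exp(N_a)\in\Gamma$, the class $n'_a:=\ell^2n_a$ is integral.

Let $\varepsilon\colon V\to V$ be the map $v\mapsto v_0\,\pt$. It commutes with $U$, so \eqref{eq:Na} gives
\[
N_aN_bN_c=\mu_{X'}(n_a,n_b,n_c)\cdot\varepsilon .
\]
The subgroup of $\Q$ generated by the matrix entries of an endomorphism, in a basis of $V_\Z$, is unchanged under conjugation by $\Gamma$. So the numbers $|\mu_{X'}(n_a,n_b,n_c)|$ are determined by the corner $p$, up to ordering. Since there are finitely many corners, there are finitely many possibilities for the cubic form in the basis $(n'_a)$.

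It remains to bound the lattice. Let $L$ be the lattice spanned by the $n'_a$, and put $n'=\sum n'_a$. The form $\mu_{X'}(n',-,-)$ is integral on $H^2(X';\Z)$, and it is nondegenerate by (1). Hence $L\subset H^2(X';\Z)\subset L^\vee$, where $L^\vee$ is the dual of $L$ for this form. This leaves finitely many possibilities.
\end{proof}

\subsection{Canonical coordinates}

\begin{proof}[Proof of Proposition \ref{prop:corner}(3)]
By \eqref{eq:compare} and \eqref{eq:Na},
\[
g^{-1}\Psi(z)=\exp\Big(t-\sum x_an_a\Big)\phi(t)=\exp\Big(-\sum u_a(q)n_a\Big)\phi(t).
\]
The right side is holomorphic at $q=0$, and its line $F^3$ has nonzero $H^0$-component there. So for all $z$ near $0$, the line $F^3$ of $g^{-1}\Psi(z)$ is spanned by a unique vector of the form
\[
e^{\tau(z)}\big(1+A(z)+B(z)\,\pt\big),
\]
with $\tau$, $A$, $B$ holomorphic and valued in $H^2_\C$, $(H_2)_\C$, $\C$ respectively. Comparing \eqref{eq:compare} with \eqref{eq:factor}, we find that
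\[
t=\sum x_an_a+\tau(z),\qquad\partial f_{X'}(t)=A(z).
\]

The functions $\hat z_a:=z_a\exp(2\pi i\,m_a(\tau(z)))$ are local coordinates at $p$. The first equation says that $\hat z_a\circ\bar\varphi=e^{2\pi i\,m_a(t)}$. The second then says that
\[
\frac1{(2\pi i)^2}\sum_\beta\GW_\beta(X')\,\beta\,e^{2\pi i\,\beta\cdot t}
\]
is a convergent power series in the functions $e^{2\pi i\,m_a(t)}$. By uniqueness of Fourier coefficients, every $\beta$ with $\GW_\beta(X')\ne0$ is a non-negative combination of the $m_a$. Since $\beta\neq0$, it is positive on $\Pi^\circ$.
\end{proof}

\section{Walls of the nef cone}\label{sec:walls}

\subsection{Primitive contractions}

We recall the structure of the nef cone away from the cubic $\{D^3=0\}$.

\begin{thm}[\cite{Kaw88,Wil92,Wil99}]\label{thm:wilson}
Let $X'$ be a Calabi--Yau threefold.
\begin{enumerate}
\item The cone $\Nef(X')$ is locally rational polyhedral near any class with $D^3>0$. A facet containing such a class is orthogonal to the ray of curves contracted by a primitive birational contraction $X'\to\bar X$, and its linear span is pulled back from $\bar X$.
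\item The contraction is small \emph{(Type I)}, or contracts an irreducible divisor $E$ to a point \emph{(Type II)}, or contracts an irreducible divisor $E$ to a smooth curve, over which $E$ is a conic bundle \emph{(Type III)}.
\item In Type I, some class $\beta$ on the ray has $\GW_\beta(X')\ne0$. The same holds in Type III, unless $E$ is an elliptic quasi-ruled surface, in which case $E^3=0$.
\end{enumerate}
\end{thm}

Part (3) summarizes the calculations of \cite[Sections 1--3]{Wil99}.

Let $(L,\mu,\Pi)$ be a lattice with a cubic form and a cone. A \emph{reflection wall} of $\Pi$ is a hyperplane which meets $\Pi^\circ$ and is fixed pointwise by a non-trivial automorphism of $(L,\mu)$. Reflection walls are rational.

\begin{lem}\label{lem:walls}
Let $X'$ and $\Pi$ be as in Proposition \ref{prop:corner}. Then every facet of $\Nef(X')$ whose relative interior meets $\Pi^\circ$ lies in a reflection wall of $\Pi$.
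\end{lem}

\begin{proof}
Let $D\in\Pi^\circ$ lie in the relative interior of such a facet. Then $D^3>0$, so Theorem \ref{thm:wilson} applies. By Proposition \ref{prop:corner}(3), all Gromov--Witten invariants on the contracted ray vanish. This excludes Type I. In Type II we would have $D\cdot E\cdot x=0$ for all $x$, contradicting Proposition \ref{prop:corner}(1). So the contraction has Type III, and $E^3=0$.

Let $\eta$ be the class of a general fibre of $E$, so that $E\cdot\eta=-2$ by adjunction. The map
\[
s(x):=x+(x\cdot\eta)E
\]
preserves $H^2(X';\Z)$, fixes $\eta^\perp$, and sends $E$ to $-E$. If $x\in\eta^\perp$, then $x^2E=0$, because $x$ is pulled back from $\bar X$ and $E$ maps to a curve. Hence $(x+aE)^3=x^3+3a^2xE^2$ is an even function of $a$. So $s$ preserves the cubic form.
\end{proof}

\subsection{Finiteness of reflection walls}

\begin{lem}\label{lem:finite}
Let $L$ be a lattice with an integral cubic form $\mu$, and let $\Pi$ be a rational simplicial cone of full dimension whose interior consists of Hodge--Riemann classes. Then $\Pi$ has finitely many reflection walls.
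\end{lem}

\begin{proof}
Form $V$, $Q$ and $\cD$ from $L$ as in Section \ref{ss:hodge}, with the lattice $\Z\oplus L\oplus L^*\oplus\Z$. Choose generators $n_a$ of $\Pi$ so divisible that the operators $e^{n_a}$ preserve this lattice. By Lemma \ref{lem:positive}(1), the map
\[
\theta(x_1,\dots,x_h):=\exp\Big(\sum x_an_a\Big)\phi_0
\]
takes values in $\cD$ when all $\Im x_a>0$. It is therefore the lift of a period map on a product of punctured discs, with unipotent monodromy. By Theorem \ref{thm:tame}(2), for large $r_0$ the set
\[
\mathfrak S:=\{\theta(iy_1,\dots,iy_h):\ y_a\ge r_0\}
\]
is contained in a finite union of Siegel sets. So only finitely many integral symplectic transformations $s$ satisfy $s\mathfrak S\cap\mathfrak S\ne\emptyset$ \cite[Th\'eor\`eme 15.4]{Bor}.

An automorphism $s$ of $(L,\mu)$ extends to an integral symplectic transformation of $V$, and $s(e^t\phi_0)=e^{s(t)}\phi_0$. If $s$ fixes a point of $\Pi^\circ$, then after rescaling that point we see that $s$ fixes a point of $\mathfrak S$. So there are finitely many such $s$.
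\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Discard from $\cT$ any triple which does not arise in Proposition \ref{prop:corner}. For each remaining triple, cut the cone along its reflection walls. By Lemma \ref{lem:finite}, this produces finitely many rational polyhedral cones. For each of them, form the sum $H$ of the primitive generators of its extremal rays. Let $d$ be the largest of the finitely many numbers $H^3$ obtained in this way.

Now let $\omega\in\Amp(X')$ be totally irrational, and let $\Pi$ be given by Proposition \ref{prop:corner}. The class $\omega$ lies on no reflection wall, so it lies in the interior of one of the pieces $\Pi'$ into which we have cut $\Pi$.

We claim that $\Pi'^{\circ}\subset\Amp(X')$. Otherwise the connected set $\Pi'^{\circ}$ contains a boundary point $D$ of the nef cone. Since $D^3>0$, the nef cone is locally polyhedral near $D$. So $\Pi'^{\circ}$ meets the relative interior of a facet. By Lemma \ref{lem:walls} it then meets a reflection wall, which is a contradiction.

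Thus the primitive generators of $\Pi'$ are nef. Their sum $H$ is ample, and $H^3\le d$ by Proposition \ref{prop:corner}(2).
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Polarized minimal models}

The next result is due to Szendr\H{o}i \cite{Sze}. We include a proof in the form that we need. It does not use mirror symmetry.

\begin{prop}\label{prop:szendroi}
Let $X$ be a Calabi--Yau threefold and $d>0$. Up to isomorphism of polarized varieties, there are finitely many pairs $(X',H)$ with $X'$ a minimal model of $X$ and $H$ an integral ample class on $X'$ with $H^3\le d$.
\end{prop}

\begin{proof}
By \cite{OP}, the class $10H$ is very ample. So all polarized Calabi--Yau threefolds of degree at most $d$ occur as fibres of finitely many smooth polarized families over smooth quasi-projective bases $S$.

The polarized Hodge structure on $H^3(X';\Z)/\text{torsion}$ is the same for all minimal models \cite[Section 4]{Kol}. So the pairs in question lie in a single fibre of the period map of each $S$, taken modulo the full integral symplectic group. This fibre is closed analytic and definable, hence algebraic \cite{BKT}. Stratify it by finitely many smooth connected subvarieties. Along each stratum the Hodge structure is locally constant. By the infinitesimal Torelli theorem for Calabi--Yau manifolds, the Kodaira--Spencer map vanishes along the stratum. So all polarized fibres over the stratum are isomorphic.
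\end{proof}

\subsection{Fundamental domains}

\begin{proof}[Proof of Theorem \ref{main:general}]
Let $d$ be given by Proposition \ref{prop:key}. Call $\Pi$ a \emph{bounded cone} on a minimal model $X'$ if it is generated by finitely many nonzero integral nef classes whose sum $H$ is ample and has $H^3\le d$. For given $(X',H)$ there are finitely many such cones, because only finitely many integral classes $v$ have both $v$ and $H-v$ nef.

By Proposition \ref{prop:key}, every minimal model carries a bounded cone, and hence a polarization of degree at most $d$. By Proposition \ref{prop:szendroi}, there are finitely many minimal models up to isomorphism.

An isomorphism between two polarized minimal models induces a birational automorphism of $X$. If both models are $X$ with the identity marking, it is an automorphism. So Proposition \ref{prop:szendroi} shows that $\Aut(X)$ has finitely many orbits on the bounded cones on $X$. It also shows that $\Bir(X)$ has finitely many orbits on the set of bounded cones on all minimal models.

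Let $(\cC,G)$ be either $(\Amp(X),\Aut(X))$ or $(\Mov(X),\Bir(X))$. Let $\Pi_0\subset\cC^+$ be the rational polyhedral cone generated by a set of representatives of these orbits. By Proposition \ref{prop:key}, $G\cdot\Pi_0$ contains a dense subset of $\cC$. Proposition \ref{prop:looijenga} now provides the fundamental domain.
\end{proof}

\subsection{Batyrev threefolds}

\begin{lem}\label{lem:deform}
The property of having an algebraic mirror is invariant under deformation.
\end{lem}

\begin{proof}
In a smooth family, the cubic form and the Gromov--Witten invariants are locally constant, and hence so is $\Phi_X$. An ample class on one fibre is ample on all nearby fibres. By Lemma \ref{lem:spread}, if the condition of Definition \ref{def:mirror} holds for one ample class on a fibre, it holds for all of them. So the set of fibres which have an algebraic mirror is both open and closed.
\end{proof}

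We use Iritani's form of the mirror theorem, which builds on \cite{Giv}.

\begin{thm}[{\cite[Theorem 6.9]{Iri}}]\label{thm:iritani}
Suppose that the lattice points of $\Delta^*$ generate $M^*$. Near the large volume limit defined by the ample cone of $Y$, the ambient A-model variation of Hodge structure of $X_\Delta$ converges. Under the mirror map, it is isomorphic to the residual B-model variation of Hodge structure of the Batyrev mirror family. The isomorphism respects the pairings, and identifies the ambient $\hat\Gamma$-integral structure with the integral structure defined by vanishing cycles.
\end{thm}

The residual B-model variation is the lowest weight part of the middle cohomology of the affine hypersurfaces with Newton polytope $\Delta^*$. It is a polarized integral variation of Hodge structure on the smooth quasi-projective variety of nondegenerate Laurent polynomials. The image of the mirror map contains every point whose imaginary part is sufficiently deep in the restriction of the ample cone of $Y$.

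\begin{proof}[Proof of Theorem \ref{main:batyrev}]
By Theorem \ref{main:general} and Lemma \ref{lem:deform}, it suffices to show that $X=X_\Delta$ has an algebraic mirror. By the connectedness condition and the hard Lefschetz theorem, every even class on $X$ is ambient. So Theorem \ref{thm:iritani} describes the whole A-model variation. It remains to compare normalizations.

In a flat frame, the top piece of the A-model Hodge filtration is spanned by the $J$-function
\[
e^\tau\Big(1+\sum_\beta\GW_\beta(X)\,e^{\beta\cdot\tau}(\beta-2\,\pt)\Big),
\]
and the next piece by this vector and its derivatives. Put $\tau=2\pi it$ and rescale $H^{2k}$ by $(2\pi i)^{-k}$. The $J$-function then becomes the vector \eqref{eq:factor} for $f=f_X$ with $c=0$, and the pairing becomes a multiple of $Q$.

After the same rescaling, the $\hat\Gamma$-class is $(1+c_2(X)/24)(1+\lambda\,\pt)$, where $\lambda$ is a rational multiple of $\zeta(3)/(2\pi i)^3$. So, up to an overall scalar, the $\hat\Gamma$-rational structure is $(1+\lambda\,\pt)\cdot V$. Multiplication by $1-\lambda\,\pt$ preserves $Q$ and identifies this rational structure with $V$. By \eqref{eq:factor}, it has the effect of replacing $c=0$ by $c=\lambda/2$.

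For this value of $c$, and for $\omega$ restricted from an ample class on $Y$, the flag $\Phi_X(t)$ is therefore in the image of the lifted period map of the mirror family whenever $t$ is near $ir\omega$ and $r$ is large. By Lemma \ref{lem:positive}, the polarization is a positive multiple of $Q$. Finally, choose a neat subgroup $\Gamma$ of finite index in the group of symplectic automorphisms of the $\hat\Gamma$-lattice, and let $\cM$ be the corresponding connected finite \'etale cover of the base of the mirror family.
\end{proof}

\appendix
\section{Groups acting on convex cones}

\begin{prop}\label{prop:looijenga}
Let $L$ be a lattice, and let $\cC\subset L_\R$ be a non-empty open convex cone whose closure contains no line. Let $G\subset\mathrm{GL}(L)$ preserve $\cC$. Suppose that $\Pi_0\subset\cC^+$ is a rational polyhedral cone such that $G\cdot\Pi_0$ contains a dense subset of $\cC$. Then the action of $G$ on $\cC^+$ has a rational polyhedral fundamental domain.
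\end{prop}

\begin{proof}
By \cite[Proposition 4.1 and Application 4.14]{Loo}, the conclusion holds provided that $G\cdot\Pi_0\supset\cC$. We verify this condition.

Let $v_a$ be nonzero integral generators of $\Pi_0$. Choose an integral functional $\xi$ which is positive on $\bar\cC\setminus\{0\}$. Its stabilizer in $G$ is finite, since it preserves both $L$ and the compact convex body $\bar\cC\cap\{\xi\le1\}$.

Given $x\in\cC$, choose a sequence $x_j=g_jy_j$ converging to $x$, with $g_j\in G$ and $y_j=\sum_ac_{ja}v_a$, where $c_{ja}\ge0$. Each $\xi(g_jv_a)$ is a positive integer, so $\sum_ac_{ja}\le\xi(x_j)$. It follows that the sequence $\xi(g_j^{-1}x_j)=\xi(y_j)$ is bounded.

The functionals $\xi\circ g_j^{-1}$ are integral and non-negative on $\cC$, and they are bounded on points converging to the interior point $x$. So only finitely many different functionals occur, and hence only finitely many different $g_j$. Passing to a subsequence on which $g_j=g$ is constant, we conclude that $x\in g\Pi_0$.
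\end{proof}

\end{document}
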